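\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[centering]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\bP}{\mathbf P}
\DeclareMathOperator{\dist}{dist}

\title[Uniqueness of the Joyce--Lee--Tsui translators]
{Two-Point Liouville Rigidity and Uniqueness of the Joyce--Lee--Tsui Translators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove, in every dimension \(n\geq2\), that a non-minimal exact Lagrangian
translator in \(\C^n\) with bounded Lagrangian angle is a Joyce--Lee--Tsui
translator as soon as one of its blow-downs is a pair of planes meeting
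along a line. Together with a theorem of Lotay, Schulze and Sz\'ekelyhidi,
this classifies the connected exact almost calibrated ancient Lagrangian
mean curvature flows with such a blow-down and distinct limiting angles.
In \(\C^2\), every non-static connected exact almost calibrated ancient flow
of entropy less than three is a Joyce--Lee--Tsui translator. The main tool
is a maximum principle for the Liouville action between two points with
equal Lagrangian angle.
\end{abstract}

\maketitle

\section{Introduction}

Singularities of Lagrangian mean curvature flow are modelled on minimal,
self-similar and translating Lagrangians. Joyce, Lee and Tsui~\cite{JLT}
constructed explicit self-similar and translating solutions by evolving
quadrics, and their expanders and translators play a central part in Joyce's
programme for the flow~\cite{Joyce}. A basic question is whether these
examples are the only solitons with their asymptotics.

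For self-expanders asymptotic to two transverse planes, uniqueness was proved
by Lotay and Neves~\cite{LN} in \(\C^2\), and by Imagi, Joyce and dos
Santos~\cite{IJS} in higher dimensions using Fukaya categories. For compact
self-similar Lagrangians in a ball, Gao, Ma and Yao~\cite{GMY} derived
rigidity from the weighted harmonicity of the Liouville form and the vanishing
of its relative class. Gao, Luo, Ma and Yin~\cite{GLMY} then classified those
with Legendrian capillary boundary.

Less is known about translators. Neves and Tian~\cite{NT} gave conditions
under which a translator is a plane. Lotay, Schulze and
Sz\'ekelyhidi~\cite{LSS} proved that an exact almost calibrated ancient flow
is a translator if it blows down to two planes with distinct angles meeting
along a line. Their theorem does not say which translators occur, and this is
the question we answer.

Throughout, \(n\geq2\), and points of \(\C^n=\C^{n-1}\times\C\) are written
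\((z,p+iq)\). A \emph{translator} is a proper Lagrangian immersion
\(x:L^n\to\C^n\) of a connected oriented manifold without boundary such that
\[
 H=T^\perp
\]
for a constant vector \(T\neq0\). Then \(L_t=L+tT\) moves by mean curvature.
We say that \(L\) has \emph{bounded Lagrangian angle} if its angle has a
bounded lift \(\theta:L\to\R\), and that it is \emph{almost calibrated} if
\(\sup\theta-\inf\theta<\pi\). It is \emph{exact} if the Liouville form
\(\lambda=\langle Jx,dx\rangle\) is exact on \(L\). It has \emph{bounded area
ratios} if its volume in every ball of radius \(r\) is at most \(Cr^n\). A
\emph{blow-down} is a limit, as Radon measures, of
\(\rho_k^{-1}L_{-\rho_k^2}\) with \(\rho_k\to\infty\).

Given \(k=(k_1,\ldots,k_{n-1})\) with all \(k_j>0\), put
\[
 N(r)=\frac{e^{r^2}\prod_j(1+k_jr^2)-1}{r^2},\qquad
 \beta(r)=\int_0^r\frac{ds}{\sqrt{N(s)}},\qquad
 \varphi_j(r)=-\int_0^r\frac{k_j\,ds}{(1+k_js^2)\sqrt{N(s)}}.
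\]
The \emph{Joyce--Lee--Tsui translator} with parameter \(k\) is the proper
embedding of \(\R^{n-1}\times\R\) given by
\begin{equation}\label{eq:JLT}
 G_k(\xi,r)=\Big(\big(\xi_j\sqrt{k_j^{-1}+r^2}\;e^{i\varphi_j(r)}\big)_{j=1}^{n-1},\
 \tfrac12(|\xi|^2-r^2)+i\beta(r)\Big).
\end{equation}
It is exact and almost calibrated, and it blows down to two planes meeting
along a line. Our main result is the converse.

\begin{theorem}\label{thm:main}
Let \(x:L^n\to\C^n\) be a non-minimal exact translator with bounded Lagrangian
angle and bounded area ratios. Suppose that some blow-down of \(L\) is the
union of two multiplicity-one planes meeting along a line. Then, after a
unitary transformation, a translation and a dilation, \(x\) is a
diffeomorphism onto the image of \(G_k\) for some \(k\).
\end{theorem}

No embeddedness, curvature bound, rate of convergence or condition on the
topology of \(L\) is assumed, and \(L\) need not be almost calibrated.
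Combining Theorem~\ref{thm:main} with~\cite{LSS} gives two classification
results for ancient flows. In both, the flow is smooth and properly immersed,
with bounded area ratios.

\begin{corollary}\label{cor:ancient}
Let \((L_t)\) be a connected, exact, almost calibrated ancient Lagrangian mean
curvature flow in \(\C^n\). Suppose that one of its blow-downs is the union of
two multiplicity-one planes that have distinct Lagrangian angles and meet
along a line. Then \((L_t)\) is a Joyce--Lee--Tsui translator, up to a
unitary transformation, a translation and a dilation.
\end{corollary}

\begin{corollary}\label{cor:C2}
A connected, exact, almost calibrated ancient Lagrangian mean curvature flow
in \(\C^2\) with entropy less than \(3\) is either a static special Lagrangian
or, up to the same transformations, a Joyce--Lee--Tsui translator.
\end{corollary}

The proof starts from the principle of~\cite{GMY} that a primitive \(u\) of
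\(\lambda\) is controlled by a weighted maximum principle. We apply this
principle to the \emph{two-point Liouville action}
\begin{equation}\label{eq:A}
 A(x_1,x_2)=u(x_2)-u(x_1)-\omega(x_1,x_2).
\end{equation}
This is the period of \(\lambda\) over a path in \(L\) closed up by a chord.
The new observation is that \(A\) obeys a maximum principle on the set
\(\{\theta(x_1)=\theta(x_2)\}\), in every dimension. Weighted versions of
Huisken's monotonicity formula control \(A\) at infinity, and it follows that
\(A\) vanishes on this set. Each level set of \(\theta\) then lies in a
Lagrangian plane, and the translator equation reduces to the ordinary
differential equations of~\cite{JLT}. No Floer theory is used.

Several ingredients have precedents. Two-point functions were used by
Brendle~\cite{Brendle} for minimal tori in \(\mathbb S^3\), and by Luo, Ma and
Yin~\cite{LMY} for minimal Lagrangian tori in \(\mathbb{CP}^2\). Lee and
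Yeon~\cite{LY} studied symplectic actions on the level sets of the Lagrangian
angle. The constraint on the angles between two Lagrangian planes of equal
phase is familiar from Lawlor~\cite{Lawlor} and Thomas--Yau~\cite{TY}. The use
of bounded functions of \(u+2t\theta\) in the monotonicity formula is due to
Neves~\cite{Neves}, and the use of exactness to separate the two sheets
appears in~\cite{LSS}.

We do not treat non-exact translators, or blow-downs whose two planes share
more than a line. For self-shrinkers the corresponding two-point equation has
a zeroth-order term of the wrong sign. The method therefore says nothing about
the uniqueness of the Clifford torus studied in~\cite{CL}.

Section~\ref{sec:prelim} contains the basic identities and a lemma on pairs of
Lagrangian planes. In Section~\ref{sec:asymptotics} we estimate the action and
prove exponential convergence of the Lagrangian angle. In
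Section~\ref{sec:rigidity} we prove the maximum principle and complete the
classification.

\section{Preliminaries}\label{sec:prelim}

We write \(\omega=\langle J\cdot,\cdot\rangle\) and identify a point of \(L\)
with its position vector when no confusion can arise. Let \(L\) be an exact
translator with bounded Lagrangian angle and bounded area ratios, and let
\(\mu\) be its volume measure. After a unitary transformation and a dilation,
\(T=-\partial_p\). Since \(H=J\nabla\theta\), the translator equation gives
\(\nabla\theta=\nabla q\). After a translation we may therefore assume that
\[
 \theta=q=\omega(x,T)\qquad\text{on }L.
\]
The immersion is minimal for a real-analytic conformal metric, so it is real
analytic. It is complete because it is proper.

Set \(\D=\Delta+\langle T,\nabla\,\cdot\,\rangle\), and fix \(u\) with
\(du=\lambda\). We have \(\nabla u=(Jx)^\top\) and \(\Delta u=\omega(x,H)\).
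Hence
\begin{equation}\label{eq:basic}
 \D x=T,\qquad \D\theta=0,\qquad \D u=\theta,\qquad
 \D e^{p}=(|\nabla p|^2-1)e^p\leq0.
\end{equation}
If \(\D_i\) denotes \(\D\) acting in the variable \(x_i\), then
\begin{equation}\label{eq:DA}
 \D_1A=\D_2A=\theta(x_2)-\theta(x_1).
\end{equation}

A spacetime point \(X=(x,t)\in L\times\R\) has position \(y(X)=x+tT\in L_t\).
In this parametrization the heat operator of the flow is \(\partial_t-\D\). We
call its solutions \emph{caloric}. The functions \(y\), \(\theta\) and
\[
 U(x,t)=u(x)+t\theta(x)
\]
are caloric, and \(\nabla U=(Jy)^\top+2t\nabla\theta\). For a spacetime point
\(X_0\) with time \(t_0\) and position \(y_0\), define
\begin{equation}\label{eq:B}
 B_{X_0}=U-U(X_0)-\omega(y_0,y)-2t_0\big(\theta-\theta(X_0)\big).
\end{equation}
This function is caloric and vanishes at \(X_0\). For \(t<t_0\),
\begin{equation}\label{eq:gradB}
 \nabla B_{X_0}=2(t_0-t)JE,\qquad
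 E:=H+\frac{(y-y_0)^\perp}{2(t_0-t)}.
\end{equation}

For any centre \((y_0,t_0)\in\C^n\times\R\), let
\[
 \Phi=\Phi_{(y_0,t_0)}=(4\pi(t_0-t))^{-n/2}e^{-|y-y_0|^2/4(t_0-t)}.
\]
We write \(\Phi_{X_0}\) when the centre is given by a spacetime point \(X_0\).
We use Huisken's formula~\cite{Huisken} in the following form. Suppose that
\(g\geq0\) is smooth, has at most linear growth, and satisfies
\((\partial_t-\D)g\leq h_+-h_-\) with \(h_\pm\geq0\). Then, for
\(t_1<t_2<t_0\),
\begin{equation}\label{eq:mono}
 \int_L g\Phi\,\Big|_{t_2}+\int_{t_1}^{t_2}\!\!\int_L\big(h_-+g|E|^2\big)\Phi
 \leq\int_L g\Phi\,\Big|_{t_1}+\int_{t_1}^{t_2}\!\!\int_L h_+\Phi.
\end{equation}
No growth condition on \(\nabla g\) is needed. Indeed, one multiplies \(\Phi\)
by a cutoff and moves all derivatives onto this product. The error terms tend
to zero because \(|H|\leq1\) and the area ratios are bounded. If the centre is
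given by a spacetime point \(X_0\), we may take \(t_2=t_0\) and replace the
first term of \eqref{eq:mono} by \(g(X_0)\).

The \emph{Gaussian ratios} are the numbers \(\int_L\Phi\), and the entropy is
their supremum. White's regularity theorem~\cite{White} provides
\(\varepsilon_n>0\) with the following property. If a smooth proper flow in an
open set of spacetime has all Gaussian ratios at most \(1+\varepsilon_n\)
there, then its curvature and all derivatives of its curvature obey uniform
interior bounds, up to the final time.

The next lemma is what makes the maximum principle work in all dimensions.

\begin{lemma}\label{lem:frames}
Let \(V,W\subset\C^n\) be Lagrangian planes whose Lagrangian angles differ by
\(\delta\) modulo \(\pi\). Any unit vectors \(e_1\in V\) and \(f_1\in W\)
extend to orthonormal bases \((e_i)\) of \(V\) and \((f_i)\) of \(W\) such that
\[
 \sum_{i=1}^n\omega(e_i,f_i)\leq|\sin\delta|.
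\]
\end{lemma}

\begin{proof}
Extend \(e_1,f_1\) to orthonormal bases and write
\[
 S=\big(\omega(e_i,f_j)\big)=\begin{pmatrix}a&b^{T}\\ c&S'\end{pmatrix},
 \qquad
 S_0=\begin{pmatrix}a&b^{T}\\ c&0\end{pmatrix}.
\]
Let \(\sigma_1\geq\sigma_2\geq\cdots\) denote singular values, and let
\(\|\cdot\|_*\) denote their sum. By the singular value decomposition, the
remaining basis vectors can be chosen so that
\(\operatorname{tr}S'=-\|S'\|_*\). It suffices to prove that
\(|a|\leq\|S'\|_*+|\sin\delta|\).

There are an orthonormal basis \((e_i')\) of \(V\) and angles \(\phi_i\) such
that \((e^{i\phi_i}e_i')\) is a basis of \(W\), and then
\(\sum\phi_i\equiv\delta\) modulo \(\pi\). The singular values of \(S\) are
the numbers \(|\sin\phi_i|\). By subadditivity of \(|\sin|\),
\[
 \sigma_1(S)-\sum_{i\geq2}\sigma_i(S)\leq|\sin\delta|.
\]
The matrix \(S_0\) has rank at most two, with
\(\sigma_1^2+\sigma_2^2=a^2+|b|^2+|c|^2\) and \(\sigma_1\sigma_2=|b||c|\).
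Hence \(\sigma_1(S_0)-\sigma_2(S_0)\geq|a|\). Finally, Mirsky's
inequality~\cite{Mirsky} gives
\[
 \sum_i|\sigma_i(S)-\sigma_i(S_0)|\leq\|S-S_0\|_*=\|S'\|_*.
\]
These three inequalities prove the claim.
\end{proof}

\section{Action estimates and asymptotics}\label{sec:asymptotics}

In this section \(L\) is as in Section~\ref{sec:prelim} and is not minimal.
Put
\[
 \theta_-=\inf\theta,\quad \theta_+=\sup\theta,\quad
 v_+=\frac{\theta-\theta_-}{\theta_+-\theta_-},\quad v_-=1-v_+,\quad
 v=\min(v_+,v_-).
\]
By \eqref{eq:mono}, the integral \(\int_Lv_\pm\Phi\) increases to a limit
\(\Theta_\pm\) as \(t\to-\infty\). The limit is independent of the centre,
because the area ratios are bounded. Taking centres on the flow gives
\(\Theta_\pm\geq\sup v_\pm=1\). From now on we assume that
\begin{equation}\label{eq:density}
 \Theta_++\Theta_-=\lim_{t\to-\infty}\int_L\Phi=2.
\end{equation}
This holds if some blow-down is a union of two multiplicity-one planes. It
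follows that \(\Theta_\pm=1\), and so
\begin{equation}\label{eq:one}
 \int_Lv_\pm\Phi\leq1\qquad\text{for every centre and every earlier time.}
\end{equation}
Constants denoted by \(C\) may depend on \(L\).

\subsection{Estimates for the action}

Let \(X\) be a spacetime point with time \(t_0\), let \(j\in\{+,-\}\), and let
\(s>0\). We denote by \(\nu^j_{X,s}\) the measure \(v_j^2\Phi_X\,\mu\) at time
\(t_0-s\). By \eqref{eq:one}, its mass is at most one.

\begin{lemma}\label{lem:concentration}
Write \(a=v_j(X)\), \(\nu=\nu^j_{X,s}\) and \(B=B_X\).
\begin{enumerate}
\item[(i)] \(\displaystyle\int_{t_0-s}^{t_0}\!\int_L|\nabla v_j|^2\Phi_X\leq1-a\),
and \(\nu(v_j<3/4)\leq8(1-a)\).
\item[(ii)] \(\nu(|B|>\sigma)\leq4(1-a)(1+16s^2/\sigma^2)\) for every
\(\sigma>0\).
\item[(iii)] For each \(c>0\) there is \(K\), independent of \(X\) and \(s\),
such that \(a\geq c\) implies
\[
 \nu\big(|B|\leq Ks,\ |y-y(X)|\leq K\sqrt s\big)\geq c^2/2.
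\]
\end{enumerate}
\end{lemma}

\begin{proof}
Apply \eqref{eq:mono} to \(g=v_j^2\). By \eqref{eq:one},
\begin{equation}\label{eq:defect}
 a^2+\int_{t_0-s}^{t_0}\!\int_L\big(2|\nabla v_j|^2+v_j^2|E|^2\big)\Phi_X
 \leq\nu(L)\leq1.
\end{equation}
This gives the first part of (i), and also
\(\int_L(v_j-v_j^2)\Phi_X\leq1-a^2\) at time \(t_0-s\). The second part
follows because \(v_j^2\leq4(v_j-v_j^2)\) where \(v_j<3/4\).

Next let \(\eta(b)=e^{-b^2/\sigma^2}\) and \(g=v_j^2\eta(B)\). Completing a
square gives
\begin{align*}
 (\partial_t-\D)g
 &=-2\eta|\nabla v_j|^2-4v_j\eta'\langle\nabla v_j,\nabla B\rangle
   -v_j^2\eta''|\nabla B|^2\\
 &\leq\Big(\frac{2\eta'^2}{\eta}-\eta''\Big)v_j^2|\nabla B|^2
 \leq\frac4{\sigma^2}\,v_j^2|\nabla B|^2.
\end{align*}
By \eqref{eq:gradB}, \(|\nabla B|\leq2s|E|\) on the time interval considered.
Hence \eqref{eq:mono} and \eqref{eq:defect} give
\begin{equation}\label{eq:gauss}
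 \int e^{-B^2/\sigma^2}\,d\nu\geq a^2-16(1-a^2)\frac{s^2}{\sigma^2}.
\end{equation}
Since \(\nu(L)\leq1\), Chebyshev's inequality yields (ii). Taking
\(\sigma=\sqrt K\,s\) in \eqref{eq:gauss} gives
\[
 \nu(|B|\leq Ks)\geq a^2-16/K-e^{-K}.
\]
By the area bound, \(\nu(|y-y(X)|>K\sqrt s)\to0\) uniformly as
\(K\to\infty\). This proves (iii).
\end{proof}

\begin{proposition}\label{prop:action}
There are \(C,\varepsilon_0>0\) such that the following hold for all
\(x_1,x_2\in L\).
\begin{enumerate}
\item[(i)] \(|A(x_1,x_2)|\leq C(1+|x_1|^2+|x_2|^2)\).
\item[(ii)] If \(0<\varepsilon\leq\varepsilon_0\) and
\(v_j(x_1),v_j(x_2)\geq1-\varepsilon\) for some \(j\), then
\[
 |A(x_1,x_2)|\leq C\varepsilon^{1/8}\big(1+|x_1-x_2|^2\big).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let \(X_i=(x_i,0)\) and \(s=1+|x_1-x_2|^2\). Write \(B_i=B_{X_i}\),
\(\Phi_i=\Phi_{X_i}\) and \(\nu_i=\nu^j_{X_i,s}\). By \eqref{eq:B},
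\begin{equation}\label{eq:difference}
 B_1-B_2=A(x_1,x_2)+\ell,\qquad \ell:=\omega(x_2-x_1,y-x_1).
\end{equation}
At time \(-s\) we have
\(\Phi_1^2/\Phi_2=e^{|x_1-x_2|^2/2s}\,\Phi_{(2x_1-x_2,0)}\). The
Cauchy--Schwarz inequality and \eqref{eq:one} therefore give
\begin{equation}\label{eq:transfer}
 \nu_1(Z)\leq2\,\nu_2(Z)^{1/2}\qquad\text{for every Borel set }Z\subset L.
\end{equation}

(i) Given \(x_1\), choose \(j\) with \(v_j(x_1)\geq1/2\). Let \(x_2\) be a
point, depending only on \(j\), at which \(v_j\) is very close to \(1\). By
Lemma~\ref{lem:concentration}(ii) and \eqref{eq:transfer}, we can arrange that
\(\nu_1(|B_2|>s)<1/8\). Lemma~\ref{lem:concentration}(iii) with \(c=1/2\) then
provides a point at time \(-s\) where
\[
 |B_1|\leq Ks,\qquad |B_2|\leq s,\qquad |y-x_1|\leq K\sqrt s.
\]
By \eqref{eq:difference}, \(|A(x_1,x_2)|\leq Cs\). Thus
\(|u|\leq C(1+|x|^2)\) on \(L\), which proves (i).

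(ii) Take \(\sigma=\varepsilon^{1/4}s\), and let \(Z\) be the set at time
\(-s\) where \(|B_1|>\sigma\) or \(|B_2|>\sigma\). By
Lemma~\ref{lem:concentration}(ii) and \eqref{eq:transfer},
\(\nu_1(Z)\leq C\varepsilon^{1/4}\). We may assume that
\(|A(x_1,x_2)|>2\sigma\). We treat the case
\[
 b:=A(x_1,x_2)-2\sigma>0;
\]
in the other case one replaces \(\ell\) by \(-\ell\). By
\eqref{eq:difference}, \(\ell+b\leq0\) outside \(Z\).

The function \(\ell\) is caloric, vanishes at \(X_1\), and satisfies
\(|\nabla\ell|\leq\sqrt s\). If \(\zeta\geq0\) is smooth, convex and
\(1\)-Lipschitz, then
\[
 (\partial_t-\D)\big(v_j^2\zeta(\ell)\big)\leq4\sqrt s\,|\nabla v_j|.
\]
Apply \eqref{eq:mono} with centre \(X_1\), and let \(\zeta(\ell)\) tend
uniformly to \((\ell+b)_+\). Lemma~\ref{lem:concentration}(i) and the
Cauchy--Schwarz inequality give
\[
 (1-\varepsilon)^2b\leq\int_Z(|\ell|+b)\,d\nu_1+C\varepsilon^{1/2}s.
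\]
The area bound gives \(\int\ell^2\,d\nu_1\leq Cs^2\). So the right side is at
most \(C\varepsilon^{1/8}s+C\varepsilon^{1/4}b\). For small
\(\varepsilon_0\) the last term can be absorbed, and (ii) follows.
\end{proof}

\subsection{Separation of the two sheets}

\begin{lemma}\label{lem:separation}
For every \(R>0\), we have \(v(x)\to0\) as \(p\to-\infty\) in the region
\(|z|\leq R\sqrt{|p|}\).
\end{lemma}

\begin{proof}
Suppose not. Then there are \(c>0\) and points \(x\in L\), with \(\tau=-p\)
arbitrarily large, such that \(|z|\leq R\sqrt\tau\) and \(v_\pm(x)\geq c\).
Let \(X=(x,-\tau)\). Its position is \((z,iq)\), so
\(|y(X)|\leq(R+1)\sqrt\tau\) for large \(\tau\).

Let \(K\) be given by Lemma~\ref{lem:concentration}(iii), and let
\(\delta\in(0,1)\) be chosen below. At time \(-(1+\delta)\tau\), consider
\[
 \mathcal G=\big\{|B_X|\leq K\delta\tau,\ |y-y(X)|\leq K\sqrt{\delta\tau}\big\}.
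\]
Then \(\nu^j_{X,\delta\tau}(\mathcal G)\geq c^2/2\) for both signs \(j\).

Fix \(X_j=(x_j,0)\) with \(v_j(x_j)\geq1-\varepsilon\). For large \(\tau\) we
have \(\Phi_X\leq C(R,K,\delta)\Phi_{X_j}\) on \(\mathcal G\), with a constant
that does not depend on \(x_j\). By Lemma~\ref{lem:concentration}(i) and (ii),
the set where \(v_j<3/4\) or \(|B_{X_j}|>\delta\tau\) has
\(\nu^j_{X_j,(1+\delta)\tau}\)-measure at most \(C\varepsilon/\delta^2\).
Choose \(\varepsilon\) small in terms of \(c,R,K,\delta\). For large \(\tau\)
there are then points \(Y_\pm\in\mathcal G\) with
\[
 v_\pm(Y_\pm)\geq\tfrac34,\qquad |B_{X_\pm}(Y_\pm)|\leq\delta\tau.
\]
The first condition gives
\(\theta(Y_+)-\theta(Y_-)\geq(\theta_+-\theta_-)/2\). Since \(X_\pm\) are
fixed, the second gives \(|U(Y_\pm)|\leq\delta\tau+O(\sqrt\tau)\). By
\eqref{eq:B},
\begin{align*}
 B_X(Y_+)-B_X(Y_-)={}&U(Y_+)-U(Y_-)-\omega\big(y(X),y(Y_+)-y(Y_-)\big)\\
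 &+2\tau\big(\theta(Y_+)-\theta(Y_-)\big).
\end{align*}
Dividing by \(\tau\) and letting \(\tau\to\infty\), we obtain
\[
 \theta_+-\theta_-\leq2(K+1)\delta+2K(R+1)\sqrt\delta.
\]
This is false if \(\delta\) was chosen small enough.
\end{proof}

Consider the rescaled flows \(L^\rho_t=\rho^{-1}L_{\rho^2t}\). In a fixed
compact subset of \(\C^n\times(-\infty,0)\), their points come from points of
\(L\) with \(p=\rho^2t+O(\rho)\) and \(|z|=O(\rho)\). By
Lemma~\ref{lem:separation}, for large \(\rho\) the flow splits there into two
open and closed parts \(L^{\rho,\pm}_t\). On these parts
\(\theta\to\theta_\pm\) uniformly as \(\rho\to\infty\).

\begin{lemma}\label{lem:planes}
Every sequence \(\rho_k\to\infty\) has a subsequence along which
\(L^{\rho_k,\pm}_t\) converges smoothly, with multiplicity one, on compact
subsets of \(\C^n\times(-\infty,0)\). The limit is a static oriented
Lagrangian linear plane \(P_\pm\) that has angle \(\theta_\pm\) and contains
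\(T\).
\end{lemma}

\begin{proof}
By \eqref{eq:one}, the Gaussian ratios of each part, restricted to a compact
set, are at most \(1+o(1)\). White's theorem gives smooth subsequential
convergence to a proper flow whose Gaussian ratios are all at most one. Since
\(\Theta_\pm=1\), the ratios of the limit centred at \((0,0)\) equal one. In
particular the limit is not empty. The equality case of the monotonicity
formula, applied at points of the limit, shows that it is a static plane of
multiplicity one. The value of the ratio at \((0,0)\) shows that this plane
contains the origin. It lies in \(\{q=0\}\), because \(q\) is bounded on
\(L\). A Lagrangian plane orthogonal to \(\partial_q\) contains
\(J\partial_q=T\).
\end{proof}

We call \(\bP=(P_+,P_-)\) a \emph{limit pair}, and we call it \emph{regular}
if \(P_+\cap P_-=\R T\). The hypothesis of Theorem~\ref{thm:main} says that
some limit pair is regular. Write \(\|x\|=(|z|^2+|p|)^{1/2}\).

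\begin{lemma}\label{lem:tangent}
Let \(x_k\in L\) satisfy \(p(x_k)\leq0\) and \(\rho_k=\|x_k\|\to\infty\).
Suppose that the rescalings by \(\rho_k\) converge to a regular pair \(\bP\).
Then, along a subsequence, \(\theta(x_k)\to\theta_j\) and
\(T_{x_k}L\to P_j\) for some \(j\).
\end{lemma}

\begin{proof}
Write \(x_k=(z_k,p_k+iq_k)\). At time \(p_k/\rho_k^2\), the point \(x_k\)
appears in the rescaled flow at position \((z_k,iq_k)/\rho_k\). Along a
subsequence these positions tend to \(y_0=(z_0,0)\) and these times tend to
\(t_0\leq0\), with \(|z_0|^2+|t_0|=1\). If \(t_0<0\), the claim follows from
Lemma~\ref{lem:planes}.

If \(t_0=0\), then \(z_0\neq0\), so \(y_0\) lies on at most one of the two
planes. Fix a small \(\delta>0\). For centres sufficiently close to
\((y_0,0)\), the Gaussian ratios of \(P_+\cup P_-\) at time \(-\delta\) are
less than \(1+\varepsilon_n/2\). For large \(k\), the corresponding ratios of
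the rescaled flows are less than \(1+\varepsilon_n\). By monotonicity the same
holds at all later times. White's theorem gives uniform smooth bounds near
\((y_0,0)\). The convergence of the tangent planes and angles for \(t<0\)
therefore extends up to \(t=0\).
\end{proof}

\subsection{Exponential convergence of the angle}

\begin{proposition}\label{prop:decay}
Suppose that some limit pair \(\bP^0\) is regular. Then \(\bP^0\) is the only
limit pair, and there is a constant \(C\) such that
\[
 v\leq Ce^{p}\qquad\text{on }L.
\]
\end{proposition}

\begin{proof}
For large \(\rho\), let \(x_\pm(\rho)\in L\) represent a point of
\(L^{\rho,\pm}_{-1}\) nearest to the origin. Let \(\bP(\rho)\) be the pair of
oriented tangent planes at these two points. The distance between two pairs is
the larger of the two distances in the oriented Grassmannian. By
Lemma~\ref{lem:planes}, the accumulation points of \(\bP(\rho)\) are exactly
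the limit pairs, and
\begin{equation}\label{eq:slow}
 \sup_{\rho\leq\rho'\leq2\rho}\dist\big(\bP(\rho),\bP(\rho')\big)\to0
 \qquad\text{as }\rho\to\infty.
\end{equation}

Choose \(\rho_k\to\infty\) with \(\bP(\rho_k)\to\bP^0\), and suppose that
\(\bP(\rho)\) does not converge. Fix
\(0<\eta<\limsup_{\rho\to\infty}\dist(\bP(\rho),\bP^0)\). We take \(\eta\) so
small that every limit pair within \(2\eta\) of \(\bP^0\) is regular, and that
the squared distance from the centre is smooth and convex on Grassmannian
balls of radius \(3\eta\). Let \(\rho_k'\) be the first of the numbers
\(2^m\rho_k\), \(m\geq0\), at which the distance from \(\bP^0\) is at least
\(\eta\). By \eqref{eq:slow}, \(\rho_k'/\rho_k\to\infty\). Along a
subsequence, \(\bP(\rho_k')\to\bP^1\) with \(\dist(\bP^1,\bP^0)=\eta\).

Consider the compact set
\[
 \Omega_k=\{x\in L:\ p\leq-\rho_k^2,\ \|x\|\leq\rho_k'\}.
\]
On it, \(\rho_k\leq\|x\|\leq\rho_k'\), and every limit pair along scales in
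this range is regular. By Lemma~\ref{lem:tangent}, for large \(k\) the set
\(\Omega_k\) splits into two relatively open and closed parts
\(\Omega_{k,j}\), on which \(\theta\) is close to \(\theta_j\). The same lemma
shows that
\[
 g(x)=\dist^2(T_xL,P^1_j)
\]
is less than \(9\eta^2\) on \(\Omega_{k,j}\), and that \(g=o(1)\) on the part
of its boundary where \(\|x\|=\rho_k'\).

The Gauss map of a mean curvature flow solves the harmonic map heat
equation~\cite{Wang}. By convexity, \(\D g\geq0\) on \(\Omega_{k,j}\). By
\eqref{eq:basic} and the maximum principle,
\[
 g\leq o(1)+9\eta^2e^{p+\rho_k^2}\qquad\text{on }\Omega_{k,j}.
\]
The point \(x_j(2\rho_k)\) belongs to \(\Omega_{k,j}\) and has
\(p=-4\rho_k^2+o(\rho_k)\). Its tangent plane tends to \(P^0_j\). Hence
\(P_j^0=P_j^1\) for both signs \(j\), a contradiction. So \(\bP^0\) is the
only limit pair.

Lemma~\ref{lem:tangent} now shows that \(v\to0\) at infinity in
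\(\{p\leq0\}\). Choose \(R>0\) such that \(v<1/4\) on \(\{p\leq-R\}\). On this
set \(v\) agrees locally with \(v_+\) or with \(v_-\), so \(\D v=0\). The
maximum principle gives \(v\leq e^{p+R}\) there. The same inequality is
trivial where \(p\geq-R\).
\end{proof}

\section{Two-point rigidity and classification}\label{sec:rigidity}

We now assume the hypotheses of Theorem~\ref{thm:main}, with the
normalizations of Section~\ref{sec:prelim}.

\subsection{Vanishing of the action}

\begin{theorem}\label{thm:vanishing}
If \(\theta(x_1)=\theta(x_2)\), then \(A(x_1,x_2)=0\).
\end{theorem}

\begin{proof}
We first construct a barrier. Let \(\mathcal V\) be the set of vectors
\(\pm2\sqrt{2n}\,\mathbf e\), where \(\mathbf e\) runs through a real
orthonormal basis of \(\C^{n-1}\). Put \(c=1/(2+16n)\) and
\[
 \Psi=\sum_{\mathbf v\in\mathcal V}e^{c(p+\langle\mathbf v,z\rangle)}.
\]
By \eqref{eq:basic},
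\begin{equation}\label{eq:Psi}
 \D\Psi\leq\big(-c+c^2(1+8n)\big)\Psi=-\frac c2\Psi<0,
 \qquad \Psi\geq e^{c(p+2|z|)}.
\end{equation}
Fix \(\varepsilon>0\), and consider
\[
 Z(x_1,x_2)=A(x_1,x_2)-\varepsilon\Psi(x_1)-\varepsilon\Psi(x_2)
 \quad\text{on}\quad
 \Sigma=\{\theta(x_1)=\theta(x_2)\}\subset L\times L.
\]

\medskip\noindent\textbf{Behaviour at infinity.}
We claim that \(\limsup Z\leq0\) at infinity in \(\Sigma\). Consider a
divergent sequence of pairs. Our estimates involve only \(|A|\), so we may
assume that \(|x_1|\leq|x_2|\to\infty\).

If \(p+2|z|\geq|x|/10\) at \(x_2\), then \(\Psi(x_2)\geq e^{c|x_2|/10}\), and
Proposition~\ref{prop:action}(i) gives \(Z\to-\infty\). Otherwise, since \(q\)
is bounded, \(p(x_2)\leq-|x_2|/2\) for large \(|x_2|\).
Proposition~\ref{prop:decay} then gives
\(v(x_1)=v(x_2)\leq Ce^{-|x_2|/2}\). By Proposition~\ref{prop:action}(ii),
\[
 |A(x_1,x_2)|\leq Ce^{-|x_2|/16}(1+|x_2|^2)\to0.
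\]
This proves the claim.

\medskip\noindent\textbf{The maximum principle.}
Suppose that \(Z\) is positive somewhere on \(\Sigma\). Then it attains its
maximum over \(\Sigma\) at some pair \(\hat x\). Since \(\Sigma\) need not be
smooth, we impose the constraint by a penalty. Choose a compact neighbourhood
of \(\hat x\) in \(L\times L\). On it choose a smooth function \(\psi\geq0\)
that vanishes only at \(\hat x\) and has zero \(2\)-jet there. Let
\((x_1,x_2)\) maximize
\[
 Z_m=Z-\psi-m\big(\theta(x_1)-\theta(x_2)\big)^2
\]
on this neighbourhood. As \(m\to\infty\), every accumulation point of these
maximizers lies in \(\Sigma\) and maximizes \(Z-\psi\) there. So the
maximizers converge to \(\hat x\), and they are interior for large \(m\).

Choose unit vectors \(e_1\in T_{x_1}L\) and \(f_1\in T_{x_2}L\) with
\(\nabla\theta(x_1)=|\nabla\theta(x_1)|e_1\) and
\(\nabla\theta(x_2)=|\nabla\theta(x_2)|f_1\). Choose \(c_1,c_2\geq0\) with
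\[
 c_1^2+c_2^2=1,\qquad c_1|\nabla\theta(x_1)|=c_2|\nabla\theta(x_2)|.
\]
Extend \(e_1,f_1\) to orthonormal bases by Lemma~\ref{lem:frames}, and set
\(W_i=(c_1e_i,c_2f_i)\). Each \(W_i\) annihilates
\(\theta(x_1)-\theta(x_2)\). For a function \(g\) on \(L\times L\), define at
\((x_1,x_2)\)
\[
 \mathcal Mg=\sum_{i=1}^n\operatorname{Hess}g(W_i,W_i)
 +c_1^2\langle T,\nabla_1g\rangle+c_2^2\langle T,\nabla_2g\rangle.
\]
At the maximum, \(\mathcal MZ_m\leq0\).

The penalty contributes zero to \(\mathcal MZ_m\), because \(\D\theta=0\) and
each \(W_i\) annihilates \(\theta(x_1)-\theta(x_2)\). Also
\(\mathcal M\psi\to0\). By \eqref{eq:DA} and Lemma~\ref{lem:frames},
\[
 \mathcal MA=\theta(x_2)-\theta(x_1)-2c_1c_2\sum_i\omega(e_i,f_i)
 \geq-2|\theta(x_1)-\theta(x_2)|,
\]
and the right side tends to zero. Hence \eqref{eq:Psi} gives
\[
 0\geq\mathcal MZ_m\geq
 \frac{\varepsilon c}{2}\big(c_1^2\Psi(x_1)+c_2^2\Psi(x_2)\big)-o(1).
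\]
This is impossible for large \(m\).

Thus \(Z\leq0\) on \(\Sigma\). Letting \(\varepsilon\to0\) gives \(A\leq0\) on
\(\Sigma\). Since \(A\) is antisymmetric, \(A=0\) on \(\Sigma\).
\end{proof}

\subsection{The profile equations}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
Let \(x_1,x_2,x_3\) lie in one level set of \(\theta=q\). By
Theorem~\ref{thm:vanishing},
\[
 0=A(x_1,x_2)+A(x_2,x_3)+A(x_3,x_1)=-\omega(x_2-x_1,x_3-x_1)
 =-\omega(z_2-z_1,z_3-z_1).
\]
So the projection of the level set to \(\C^{n-1}\) lies in an affine isotropic
subspace.

\medskip\noindent\textbf{The local form.}
We work near a point where \(H\neq0\). There \(\nabla\theta\neq0\) and \(T\)
is not tangent to \(L\). Hence \(z\) restricts to an immersion on each level
set \(\{\theta=\beta\}\). Its image is an open subset of an affine Lagrangian
plane in \(\C^{n-1}\) that depends smoothly on \(\beta\). Thus \(L\) is
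locally parametrized by
\[
 (y,\beta)\longmapsto\big(a(\beta)+Q(\beta)y,\ F(y,\beta)+i\beta\big),
 \qquad y\in\R^{n-1},\quad Q(\beta)\in U(n-1),
\]
with \(F\) real. After a \(\beta\)-dependent rigid motion of \(y\), we may
assume that
\[
 Q'=-iQK,\qquad a'=-iQb,
\]
where \(K(\beta)\) is a real symmetric matrix and \(b(\beta)\in\R^{n-1}\). The
Lagrangian condition reads \(\nabla_yF=Ky+b\). Therefore
\[
 F=\tfrac12\langle Ky,y\rangle+\langle b,y\rangle+h(\beta).
\]

The complex determinant of the coordinate vectors is
\(\det Q\cdot\big(F_\beta+i(1+|\nabla_yF|^2)\big)\). Its argument is \(\beta\)
modulo \(\pi\). Hence the argument \(\chi\in(0,\pi)\) of the second factor
depends only on \(\beta\), and
\[
 \chi'=1+\operatorname{tr}K,\qquad F_\beta=(1+|\nabla_yF|^2)\cot\chi.
\]
Comparing coefficients in \(y\) gives
\[
 K'=2\cot\chi\,K^2,\qquad b'=2\cot\chi\,Kb,\qquad h'=(1+|b|^2)\cot\chi.
\]
The first equation shows that \(K\) is diagonal in a fixed basis, say with
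entries \(\kappa_j\). Each \(\kappa_j\) vanishes either identically or
nowhere. After a fixed unitary transformation of \(\C^{n-1}\), we have
\(Q=\operatorname{diag}(e^{i\varphi_j})\) with \(\varphi_j'=-\kappa_j\).

Suppose that \(\kappa_j\equiv0\). Then \(\varphi_j\) and \(b_j\) are constant,
so \(\partial_{y_j}\) is a constant vector of \(\C^n\) that is not parallel to
\(T\). By analyticity it is tangent to all of \(L\). Both planes of every
blow-down then contain it, contrary to the hypothesis. Hence all \(\kappa_j\)
are nonzero, and the ratios \(b_j/\kappa_j\) are constant. A constant shift of
\(y\) makes \(b=0\), and then a translation makes \(a=0\).

An open subset of \(L\) is now parametrized by
\begin{equation}\label{eq:model}
 G(y,\beta)=\Big(\big(y_je^{i\varphi_j}\big)_j,\
 h+\tfrac12\sum_j\kappa_jy_j^2+i\beta\Big),
\end{equation}
where
\begin{equation}\label{eq:ode}
 \chi'=1+\sum_j\kappa_j,\qquad \kappa_j'=2\kappa_j^2\cot\chi,\qquad
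 \varphi_j'=-\kappa_j,\qquad h'=\cot\chi.
\end{equation}
This system has the first integrals
\begin{equation}\label{eq:integrals}
 \kappa_j^{-1}=d_j-2h,\qquad
 \sin\chi=C_0\,e^{h}\prod_j|d_j-2h|^{-1/2},
\end{equation}
with constants \(d_j\in\R\) and \(C_0>0\).

\medskip\noindent\textbf{Continuation.}
Let \(I\) be the maximal interval of the solution of \eqref{eq:ode} with
\(0<\chi<\pi\). Then \(G\) is an analytic immersion of the simply connected
manifold \(\R^{n-1}\times I\). Since \(L\) is complete and analytic, the local
identification extends to a local isometry
\[
 \Pi:\R^{n-1}\times I\to L;
\]
see \cite[Chapter~VI, \S6]{KN}. By analyticity, \(x\circ\Pi=G\). As \(q\) is
bounded on \(L\), the interval \(I\) is bounded.

Suppose that some \(\kappa_j\) is negative. Then \(h>d_j/2\). Since
\(\sin\chi\leq1\), \eqref{eq:integrals} shows that \(h\) is also bounded above
and that every \(|d_i-2h|\) is bounded away from zero. It then shows that
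\(\sin\chi\) is bounded away from zero. So \((\chi,\kappa)\) stays in a
compact subset of the domain of \eqref{eq:ode}, and \(I=\R\). This is a
contradiction. Hence all \(\kappa_j\) are positive.

\medskip\noindent\textbf{Identification.}
Now \(\chi\) is increasing, and by \eqref{eq:integrals} the \(\kappa_j\) are
bounded. By maximality, \(\chi\) increases from \(0\) to \(\pi\), and
\(h\to-\infty\) at both ends of \(I\). After a translation and a diagonal
unitary transformation, we may assume that
\[
 \chi(0)=\pi/2,\qquad h(0)=0,\qquad \varphi_j(0)=0.
\]
Put \(k_j=\kappa_j(0)\), and write \(h=-r^2/2\), where \(r\) has the sign of
\(\beta\). Then \eqref{eq:integrals} gives
\[
 \kappa_j=\frac{k_j}{1+k_jr^2},\qquad \cot\chi=-r\sqrt{N(r)},
\]
and \(h'=\cot\chi\) becomes \(d\beta=dr/\sqrt{N(r)}\). With
\(\xi_j=\sqrt{\kappa_j}\,y_j\), the map \eqref{eq:model} is exactly the map
\(G_k\) of \eqref{eq:JLT}.

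Since \(G_k\) is injective and proper, \(\Pi\) is an injective proper local
diffeomorphism. Since \(L\) is connected, \(\Pi\) is a diffeomorphism.
\end{proof}

\subsection{Ancient solutions}

We use two results of~\cite{LSS}. Both concern exact almost calibrated ancient
Lagrangian mean curvature flows with bounded area ratios.
\begin{enumerate}
\item[(a)] A connected such flow in \(\C^n\) is a translator if one of its
blow-downs is the static union of two Lagrangian subspaces that have distinct
angles and meet along a line.
\item[(b)] Such a flow in \(\C^2\) with entropy less than \(3\) is special
Lagrangian, a union of planes, or a translator.
\end{enumerate}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:ancient}}]
By (a), the flow is a translator. It is not minimal, because the two limiting
angles are distinct. Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:C2}}]
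By (b), it suffices to consider a non-minimal translator. Every blow-down of
an almost calibrated ancient flow in \(\C^2\) with bounded area ratios is a
finite union of planes with integer multiplicities \cite{Neves,LLS}. So
\(\Theta_++\Theta_-\) is an integer. It is at least \(2\) and less than \(3\),
so \eqref{eq:density} holds.

By Lemma~\ref{lem:planes}, a blow-down consists of two multiplicity-one planes
that contain \(T\) and have angles \(\theta_\pm\). Since
\(0<\theta_+-\theta_-<\pi\), the planes are distinct. They therefore meet
exactly along \(\R T\), and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Brendle}
S. Brendle, Embedded minimal tori in \(S^3\) and the Lawson conjecture,
\textit{Acta Math.} \textbf{211} (2013), 177--190.

\bibitem{CL}
I. Castro and A. M. Lerma, The Clifford torus as a self-shrinker for the
Lagrangian mean curvature flow, \textit{Int. Math. Res. Not. IMRN}
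\textbf{2014} (2014), 1515--1527.

\bibitem{GLMY}
D. Gao, Y. Luo, H. Ma and J. Yin, Classification of compact Lagrangian
self-similar submanifolds with Legendrian capillary boundary in the unit ball,
arXiv:2608.14431.

\bibitem{GMY}
D. Gao, H. Ma and Z. Yao, Relative Liouville rigidity for Lagrangian
self-similar submanifolds with Legendrian boundary, arXiv:2606.24683.

\bibitem{Huisken}
G. Huisken, Asymptotic behavior for singularities of the mean curvature flow,
\textit{J. Differential Geom.} \textbf{31} (1990),285--299.

\bibitem{IJS}
Y. Imagi, D. Joyce and J. Oliveira dos Santos, Uniqueness results for special
Lagrangians and Lagrangian mean curvature flow expanders in \(\C^m\),
\textit{Duke Math. J.} \textbf{165} (2016), 847--933.

\bibitem{Joyce}
D. Joyce, Conjectures on Bridgeland stability for Fukaya categories of
Calabi--Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow,
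\textit{EMS Surv. Math. Sci.} \textbf{2} (2015), 1--62.

\bibitem{JLT}
D. Joyce, Y.-I. Lee and M.-P. Tsui, Self-similar solutions and translating
solitons for Lagrangian mean curvature flow, \textit{J. Differential Geom.}
\textbf{84} (2010), 127--161.

\bibitem{KN}
S. Kobayashi and K. Nomizu, \textit{Foundations of Differential Geometry},
Vol.~I, Interscience, New York, 1963.

\bibitem{LLS}
B. Lambert, J. D. Lotay and F. Schulze, Ancient solutions in Lagrangian mean
curvature flow, \textit{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) \textbf{22}
(2021), 1169--1205.

\bibitem{Lawlor}
G. Lawlor, The angle criterion, \textit{Invent. Math.} \textbf{95} (1989),
437--446.

\bibitem{LY}
J. Lee and E. Yeon, The Lagrangian Willmore conjecture in \(\C^2\),
arXiv:2611.39701.

\bibitem{LN}
J. D. Lotay and A. Neves, Uniqueness of Lagrangian self-expanders,
\textit{Geom. Topol.} \textbf{17} (2013), 2689--2729.

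\bibitem{LSS}
J. D. Lotay, F. Schulze and G. Sz\'ekelyhidi, Ancient solutions and
translators of Lagrangian mean curvature flow, \textit{Publ. Math. Inst.
Hautes \'Etudes Sci.} \textbf{140} (2024), 1--35.

\bibitem{LMY}
Y. Luo, H. Ma and J. Yin, Uniqueness of embedded minimal Lagrangian tori in
\(\mathbb{CP}^2\), arXiv:2609.18749.

\bibitem{Mirsky}
L. Mirsky, Symmetric gauge functions and unitarily invariant norms,
\textit{Quart. J. Math. Oxford} (2) \textbf{11} (1960), 50--59.

\bibitem{Neves}
A. Neves, Singularities of Lagrangian mean curvature flow: zero-Maslov class
case, \textit{Invent. Math.} \textbf{168} (2007), 449--484.

\bibitem{NT}
A. Neves and G. Tian, Translating solutions to Lagrangian mean curvature flow,
\textit{Trans. Amer. Math. Soc.} \textbf{365} (2013), 5655--5680.

\bibitem{TY}
R. P. Thomas and S.-T. Yau, Special Lagrangians, stable bundles and mean
curvature flow, \textit{Comm. Anal. Geom.} \textbf{10} (2002), 1075--1113.

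\bibitem{Wang}
M.-T. Wang, Gauss maps of the mean curvature flow, \textit{Math. Res. Lett.}
\textbf{10} (2003), 287--299.

\bibitem{White}
B. White, A local regularity theorem for mean curvature flow, \textit{Ann. of
Math.} (2) \textbf{161} (2005), 1487--1519.

\end{thebibliography}
\end{document}
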